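\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\begin{document}

\title{\bf The Hurwitz--Radon bound for complete families of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic zero. We write
$M_R$ for the space of $R\times R$ matrices over $k$ and $\PP(V)$ for the
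space of lines in a vector space $V$. Our main result is this.

\smallskip\noindent
{\bf Theorem.} {\sl Let $Y\subseteq\PP(M_R)$ be a closed subvariety of
dimension $N-1$ such that every matrix $D$ on $Y$ has a scalar square and
has rank at least $R/2$. Then
\[
R\geq 2^{\lfloor N/2\rfloor}.
\]
For a closed subvariety of $\PP(M_R\oplus M_R)$ of dimension $N-1$ on which
$AB=BA$ is scalar and $\rk A+\rk B\geq R$, one has
$R\geq 2^{\lfloor (N-1)/2\rfloor}$.}

\smallskip\noindent
Spin representations attain both bounds for every $N$. Hence the classical
lower bound on the size of a linear system of anticommuting matrices
survives unchanged when linearity is replaced with completeness. The theorem
includes the Buchweitz--Greuel--Schreyer bound for matrix factorizations all
of whose entries have one degree, and it does so on an arbitrary projective
variety. For complete families of similitudes we recover the Hurwitz--Radon
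numbers in six of the eight residue classes, and up to a factor $2$ in the
other two.
\end{abstract}

{\par\narrower\noindent
2020 Mathematics Subject Classification: 15A66, 13D02, 13C14, 14F06,
11E25\par}

\section{Introduction}

{\em Anticommuting matrices\/} are exponentially large. If $N$ invertible
matrices anticommute in pairs, their size is at least
$2^{\lfloor N/2\rfloor}$. This fact lies behind the dimension of the space
of spinors, and its orthogonal version is the theorem of Hurwitz
\cite{hurwitz} and Radon \cite{radon} on the composition of quadratic forms;
see \cite{shapiro} for the history. Geometrically, such results limit the
dimension of a {\em linear\/} space of matrices with scalar square. The
algebraic proofs polarize the identity $D^2=f\cdot 1$ and obtain a module
over a Clifford algebra. The topological proofs, cf.\ \cite{alp}, extract a
power of $2$ from the $K$-theory of a projective space. Linearity is
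essential to both. Indeed, Pfister \cite{pfister} showed that, once
denominators are admitted, a sum of $2^m$ squares can be composed by means of
matrices of size only $2^m$.

The same exponential is expected in a number of {\em non-linear\/} problems.
Buchweitz, Greuel and Schreyer \cite{bgs} conjectured that a non-trivial
matrix factorization of an isolated hypersurface singularity in $N$ variables
is at least as large as that of a quadric, that is, has size at least
$2^{\lfloor (N-1)/2\rfloor}$. Erman \cite{erman} proved such a bound for
generic polynomials. For a square-zero matrix over a local ring of dimension
$N$ that has non-zero homology of finite length and admits a flag, Avramov,
Buchweitz and Iyengar \cite{abi} conjectured the bound $2^N$. Over regular
rings, this holds for free resolutions in characteristic different from $2$
by work of Walker \cite{walker}, and in general in characteristic $2$ by work
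of VandeBogert \cite{vandebogert}. In characteristic zero it fails
\cite{iw}.

In this paper we solve the problem that lies between these two groups of
questions. We replace the linear space with an arbitrary projective variety
of matrices, and we determine the least possible size. Nothing is assumed
about the degree, the singularities or the cohomology of the variety, and no
flag is required.

Let $k$ be an algebraically closed field of characteristic zero, let $M_R$ be
the space of $R\times R$ matrices over $k$, and let $\PP(V)$ denote the space
of lines in $V$. Varieties are understood to be irreducible and reduced.

\medskip\noindent
{\bf Theorem.} {\sl Let $N\geq 1$.

\noindent{\rm (i)} Let $Y\subseteq \PP(M_R)$ be a closed subvariety of
dimension $N-1$ such that, for every $[D]\in Y$, the matrix $D^2$ is scalar
and $\rk D\geq R/2$. Then $R\geq 2^{\lfloor N/2\rfloor}$.

\noindent{\rm (ii)} Let $Y\subseteq \PP(M_R\oplus M_R)$ be a closed
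subvariety of dimension $N-1$ such that, for every $[A,B]\in Y$, the matrices
$AB$ and $BA$ are equal to the same scalar and $\rk A+\rk B\geq R$. Then
$R\geq 2^{\lfloor (N-1)/2\rfloor}$.

\noindent For every $N$, each bound is attained by a linear subvariety.}
\medskip

The rank condition matters only where the scalar vanishes, and there it says
that $D$ is an acyclic differential. It takes the place of the non-degeneracy
of the quadratic form, and it cannot be dropped, since the strictly upper
triangular block matrices form a linear space of dimension
$\lfloor R^2/4\rfloor$. The theorem is not a formal consequence of the linear
case. For example, the direct sum of Clifford modules for two quadratic forms
$f_1$ and $f_2$ satisfies the hypotheses on the locus $f_1=f_2=0$, but in
general not on the linear span of that locus. The general bound for maps of
constant rank \cite{lazpos} allows the dimension of $Y$ to grow linearly with
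$R$, whereas the theorem says that it grows logarithmically.

As a consequence we obtain the Buchweitz--Greuel--Schreyer bound, with its
exact constant, for matrix factorizations whose entries are forms of a single
degree (Corollary \ref{cor}). We do {\em not\/} settle that conjecture in
general: our method gives no such bound when the entries have different
degrees.

The proof studies the bundle $\cZ_0$ of centralizers of $D$. Its class in
$K$-theory is determined by $R$, it has a linear resolution, and it has a
global section, the identity matrix. We compute the Euler characteristic of
$\cZ_0$ against a test sheaf in two ways. For one parity of the dimension
this is already sharp. For the other parity the trace contributes a second
time, and we must show that the two contributions are independent. This
comes down to the vanishing of a secondary class, which we prove by means of
the space of all contracting homotopies.

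Several ingredients are due to others. Pairing a complex with a sheaf whose
cohomology vanishes at prescribed twists is the method of Eisenbud and
Schreyer \cite{es}. The ideal test sheaf would be an Ulrich sheaf
\cite{esw}, but such a sheaf need not exist \cite{anghel}. We use instead the
asymptotic substitutes in positive characteristic constructed by Ma \cite{ma}
and by Iyengar, Ma and Walker \cite{imw}. Passing from a complex to its
endomorphisms is akin to the use of the tensor square in \cite{walker}, and
differential forms built from a contracting homotopy are familiar from the
theory of residue currents \cite{aw}.

\section{The rank lemma for complete families}
\label{statement}

In this section and the next, the algebraically closed field $k$ may have any
characteristic. We treat two cases side by side.

In the {\em ungraded case\/}, $W$ is a vector space of dimension $R$, and
$E_j=\End(W)$ for every integer $j$. In the {\em graded case\/},
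$W=W_0\oplus W_1$ is a $\mathbb Z/2$-graded vector space with
$\dim W_0=\dim W_1=R$, and $E_j$ is the space of endomorphisms of parity $j$.
A subscript $j$ on a space of homomorphisms likewise selects the part of
parity $j$, and is to be ignored in the ungraded case. In either case, every
$E_j$ has dimension
\[
w=R\dim W .
\]
Thus $w=R^2$ in the ungraded case and $w=2R^2$ in the graded one.

By a {\em complete family of acyclic differentials\/} we mean a closed
subvariety $Y$ of $\PP(E_1)$ such that $\ker D=\im D$ for every $[D]\in Y$.
Fix such a family, and let $n=\dim Y$. We write $\cO(1)$ for the restriction
of the hyperplane bundle, $\cW$ for the trivial bundle $W\otimes\cO$, and
$D\colon\cW\to\cW(1)$ for the tautological morphism. Since $D$ has constant
rank, its kernel $\cK$ is a subbundle of $\cW$.

Locally on $Y$, choose a complement of $\cK$ in $\cW$, graded in the graded
case. Let $h\colon \cW\to\cW(-1)$ be zero on the complement and be the
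inverse of $D$, with values in the complement, on $\cK$. Then
\begin{equation}
Dh+hD=1,\qquad hh=0.
\label{contr}
\end{equation}
We refer to $h$ as the {\em contracting homotopy\/} of the complement.

The {\em endomorphism complex\/} $\cC$ of the family has the terms
$\cC_j=E_j\otimes\cO(-j)$, for $j\in\mathbb Z$, and the differential
\[
\partial\colon \cC_j\longrightarrow \cC_{j-1},\qquad
\partial X=DX-(-1)^jXD .
\]
We denote the kernel of this morphism by $\cZ_j$. The fibre of $\cZ_0$ at
$[D]$ is the centralizer of $D$ in $E_0$, and the identity matrix is a
nowhere vanishing section $1$ of $\cZ_0$.

\begin{Lemma}
\label{lemK}
The sheaves $\cZ_j$ are vector bundles, and the sequences
\begin{equation}
0\longrightarrow \cZ_j\longrightarrow\cC_j\longrightarrow\cZ_{j-1}
\longrightarrow 0
\label{ses}
\end{equation}
are exact. In the Grothendieck group of vector bundles on $Y$,
\begin{equation}
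[\cZ_0]+[\cZ_0(1)]=w\,[\cO].
\label{Kid}
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{contr}, we have $\partial(hX)+h\,\partial X=X$. Hence $\cC$ is
locally contractible, which proves the first two claims.

A local section $X$ of $\cZ_j(j)$ satisfies $DX=(-1)^jXD$ and therefore
preserves $\cK$. If $X$ vanishes on $\cK$, then $XD=0$, so that $DX=0$ and
$X$ takes values in $\cK$. Conversely, every $X\colon\cW/\cK\to\cK$ of parity
$j$ lies in $\cZ_j(j)$. Finally, a local endomorphism $x$ of $\cK$ of parity
$j$ is the restriction of the section $xDh+(-1)^jhxD$ of $\cZ_j(j)$. So
restriction to $\cK$ gives an exact sequence
\[
0\longrightarrow \Hom(\cW/\cK,\cK)_j\longrightarrow \cZ_j(j)\longrightarrow
\Hom(\cK,\cK)_j\longrightarrow 0 .
\]
Consequently $[\cZ_j(j)]=[\Hom(\cW,\cK)_j]=R\,[\cK]$, independently of $j$.
In particular $[\cZ_{-1}]=[\cZ_0(1)]$, and \eqref{Kid} follows from
\eqref{ses} with $j=0$.
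\end{proof}

The sequences \eqref{ses} are locally split, so they stay exact when tensored
with any coherent sheaf $\cU$. Their connecting homomorphisms compose to a
map
\[
\delta\colon H^0(Y,\cZ_0\otimes\cU)\longrightarrow H^n(Y,\cZ_n\otimes\cU)
\]
which is natural in $\cU$.

We call $n$ {\em critical\/} if it is even in the ungraded case, or odd in
the graded case. Suppose that $n$ is critical. Let $\Tr\colon E_{n+1}\to k$
be the trace in the ungraded case and the supertrace in the graded case. This
linear form is non-zero, and it annihilates $\partial\cC_{n+2}$. Hence it
induces a surjection
\[
\varepsilon\colon \cZ_n\cong\cC_{n+1}/\partial\cC_{n+2}\longrightarrow
\cO(-n-1).
\]
We define the {\em secondary class\/} of the family to be
\begin{equation}
\tau=\varepsilon\delta(1)\in H^n(Y,\cO(-n-1)).
\label{tau}
\end{equation}

\begin{Lemma}
\label{lemtau}
If $k$ has characteristic zero and $n$ is critical, then $\tau=0$.
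\end{Lemma}

\begin{proof}
Let $\rho\colon J\to Y$ be the variety of complements of $\cK$ in $\cW$,
graded in the graded case. It is a torsor under the vector bundle
$\Hom(\cW/\cK,\cK)_0$, and hence a Zariski locally trivial bundle of affine
spaces. Let $(\cA^\bullet,d)$ be the direct image under $\rho$ of the
relative de Rham complex. The operator $d$ is $\cO$-linear. By the Poincar\'e
lemma for polynomial forms, which requires characteristic zero, $\cA^\bullet$
is a resolution of $\cO$. Thus, for a vector bundle $\mathcal V$ on $Y$, a
closed global section of $\cA^j\otimes\mathcal V$ determines a class in
$H^j(Y,\mathcal V)$. Whenever such a section lifts globally along a
surjection of vector bundles, the image of its class under the connecting
homomorphism is represented, up to sign, by $d$ of the lift.

The contracting homotopy of the universal complement is a global section $h$
of $\cA^0\otimes\cC_1$. Since $dD=0$, differentiation of \eqref{contr} gives
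\begin{equation}
D\,dh+dh\,D=0,\qquad h\,dh+dh\,h=0 .
\label{anti}
\end{equation}
Here matrices of forms are multiplied by the matrix product and the exterior
product, without further signs. Put
\[
\omega_j=h\,(dh)^j\in\Gamma(Y,\cA^j\otimes\cC_{j+1}).
\]
By \eqref{contr} and the first identity in \eqref{anti},
\[
\partial\omega_j=(Dh+hD)(dh)^j=(dh)^j,\qquad d\omega_j=(dh)^{j+1}.
\]
By induction on $j$, the class $\delta(1)$ is represented, up to sign, by
$(dh)^n=\partial\omega_n$. Therefore $\pm\tau$ is represented by the form
$\Tr\omega_n$.

The universal complement is the kernel of $h$. By \eqref{anti}, the operator
$dh$ preserves both $\ker D$ and $\ker h$, so it is block diagonal for the
decomposition $\rho^*\cW=\ker D\oplus\ker h$. The diagonal blocks of $h$ are
zero, and hence so are those of $\omega_n$. In the graded case the
decomposition is graded. In either case $\Tr\omega_n=0$.
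\end{proof}

We can now state the result from which the others will be derived.

\begin{Theorem}[Rank lemma]
\label{main}
Let $Y$ be a complete family of acyclic differentials of dimension $n$. Then
$w\geq 2^{n+1}$. If $k$ has characteristic zero and $n$ is critical, then
$w\geq 2^{n+2}$. Consequently, in characteristic zero,
\[
R\geq 2^{\lfloor n/2\rfloor+1}\quad\text{in the ungraded case},\qquad
R\geq 2^{\lceil n/2\rceil}\quad\text{in the graded case}.
\]
\end{Theorem}

The identity \eqref{Kid} alone does not restrict Chern characters, because
$[\cO]+[\cO(1)]$ is rationally invertible. The information has to come from
the section $1$.

\section{Proof of the rank lemma}
\label{proof}

For $n=0$ the theorem says that $R\geq 2$ in the ungraded case and $R\geq 1$
in the graded one, which is clear. We therefore suppose that $n\geq 1$. For
the moment we also suppose that $k$ has characteristic $p>0$. The letter $q$
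runs through the powers of $p$. The constants implied by the symbol
$O(\,\cdot\,)$ may depend on everything except $q$.

The first lemma is a version of the construction in \cite{ma} and
\cite{imw}. We include the proof, since it is short. It uses the standard
estimate
\begin{equation}
h^i(\mathcal G\otimes M^{\otimes q})=O(q^s),
\label{growth}
\end{equation}
valid for a line bundle $M$ and a coherent sheaf $\mathcal G$ with support of
dimension at most $s$ on a projective scheme over a field; see
\cite{debarre} (Proposition 1.31).

\begin{Lemma}
\label{lemtest}
Let $Y$ be a closed subvariety of dimension $n$ of a projective space over
$k$, of degree $e$. Let $0<d_1<\dots<d_n$ be integers, and put
$T(t)=\prod_{j}(t+d_j)$. There are coherent sheaves $\cU_q$ on $Y$ such that,
for every fixed integer $t$,
\[
h^i(Y,\cU_q(t))=
\begin{cases}
e\,q^n\,|T(t)|+O(q^{n-1}) & \text{if } i=\#\{j:\ t+d_j<0\},\\
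O(q^{n-1}) & \text{otherwise.}
\end{cases}
\]
\end{Lemma}

\begin{proof}
A general linear projection $\pi\colon Y\to\PP^n$ is finite and surjective of
degree $e$. Multiplication of binary linear forms is a finite flat morphism
$\sigma\colon(\PP^1)^n\to\PP^n$, and $\sigma^*\cO(1)=\cO(1,\dots,1)$. Put
$M_t=\cO(t+d_1,\dots,t+d_n)$. Let $F\colon Y\to Y$ be the absolute Frobenius
morphism that raises functions to the power $q$, and let
\[
\cU_q=F_*\pi^*\sigma_*\bigl(M_0^{\otimes q}\bigr).
\]
The projection formula gives $\cU_q(t)=F_*\pi^*\sigma_*(M_t^{\otimes q})$.
Since $F$, $\pi$ and $\sigma$ are finite and $k$ is perfect,
\[
h^i(Y,\cU_q(t))=h^i\bigl((\PP^1)^n,\ \sigma^*\pi_*\cO_Y\otimes
M_t^{\otimes q}\bigr).
\]
The sheaf $\pi_*\cO_Y$ has rank $e$. So, for some $b$, it contains
$\cO(-b)^{\oplus e}$, with a quotient supported in dimension less than $n$.
By \eqref{growth}, the number above differs by $O(q^{n-1})$ from
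\[
e\cdot h^i\bigl((\PP^1)^n,\ \cO(q(t+d_1)-b,\dots,q(t+d_n)-b)\bigr).
\]
The K\"unneth formula finishes the proof.
\end{proof}

For the rest of this section we take $d_j=j$ and put $\nu_q=e\,n!\,q^n$. Then
\begin{align}
h^i(\cU_q(-j))&=O(q^{n-1})\qquad (1\leq j\leq n,\ \text{all } i),
\label{van}\\
h^0(\cU_q),\ \ \chi(\cU_q),\ \ h^n(\cU_q(-n-1))&=\nu_q+O(q^{n-1}).
\label{ends}
\end{align}
The next two lemmas compute an Euler characteristic exactly and bound it from
below.

\begin{Lemma}
\label{lemdiff}
Let $\zeta$ and $v$ be complex numbers. For each $q$, let $P_q$ be a complex
polynomial of degree at most $n$ such that
\[
P_q(t)+\zeta P_q(t+1)=v\,\chi(\cU_q(t))\qquad (t\in\mathbb Z).
\]
Then $(1+\zeta)^{n+1}P_q(0)=v\,\nu_q+O(q^{n-1})$.
\end{Lemma}

\begin{proof}
We calculate modulo $O(q^{n-1})$. By \eqref{van}, we have
$P_q(-j)\equiv(-\zeta)^jP_q(0)$ for $0\leq j\leq n$. The difference of order
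$n+1$ of $P_q$ is zero, whence
\[
P_q(1)=\sum_{j=1}^{n+1}(-1)^{j-1}\binom{n+1}{j}P_q(1-j)
\equiv\sum_{j=1}^{n+1}\binom{n+1}{j}\zeta^{j-1}P_q(0).
\]
Thus $v\,\nu_q\equiv P_q(0)+\zeta P_q(1)\equiv(1+\zeta)^{n+1}P_q(0)$.
\end{proof}

With Section \ref{complements} in mind, we state the lower bound for summands
of $\cC$.

\begin{Lemma}
\label{lemlower}
Let $\cC'$ be a direct summand of the complex $\cC$ whose terms have the form
$E_j'\otimes\cO(-j)$, for subspaces $E_j'\subseteq E_j$ with $1\in E_0'$. Let
$\cZ_j'$ be its bundles of cycles. Then
\begin{equation}
\chi(\cZ_0'\otimes\cU_q)\geq c\,\nu_q-O(q^{n-1})
\label{lower}
\end{equation}
with $c=1$. If $n$ is critical, $\tau=0$, and $\Tr$ is non-zero on
$E'_{n+1}$, then \eqref{lower} holds with $c=2$.
\end{Lemma}

\begin{proof}
The sequences \eqref{ses} restrict to exact sequences of vector bundles for
$\cC'$. By \eqref{van}, for $1\leq j\leq n$ and all $i$, the connecting
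homomorphism
\begin{equation}
H^{i}(\cZ_{j-1}'\otimes\cU_q)\longrightarrow H^{i+1}(\cZ_j'\otimes\cU_q)
\label{conn}
\end{equation}
has kernel and cokernel of dimension $O(q^{n-1})$. For $i\geq 1$ the group
$H^{i+n}(\cZ_n'\otimes\cU_q)$ is zero, so
$h^i(\cZ_0'\otimes\cU_q)=O(q^{n-1})$. Hence it suffices to prove
\eqref{lower} with $h^0$ in place of $\chi$.

The section $1$ embeds $\cO$ in $\cZ_0'$ as a subbundle. Therefore
$u\mapsto 1\otimes u$ embeds $H^0(\cU_q)$ in $H^0(\cZ_0'\otimes\cU_q)$. By
\eqref{ends}, this gives the claim with $c=1$.

Under the additional hypotheses, consider the composite
\[
H^0(\cZ_0'\otimes\cU_q)\stackrel{\delta}{\longrightarrow}
H^n(\cZ_n'\otimes\cU_q)\stackrel{\varepsilon}{\longrightarrow}
H^n(\cU_q(-n-1)).
\]
The first map is a composite of maps \eqref{conn}, so its cokernel has
dimension $O(q^{n-1})$. The second map is onto, because
$\varepsilon\colon\cZ_n'\to\cO(-n-1)$ is onto and $H^n$ is right exact. By
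\eqref{ends}, the composite has rank at least $\nu_q-O(q^{n-1})$.

Now view $u\in H^0(\cU_q)$ as a morphism $\cO\to\cU_q$. Naturality gives
$\varepsilon\delta(1\otimes u)=u_*\tau=0$. So the kernel of the composite
also has dimension at least $\nu_q-O(q^{n-1})$. Adding the two estimates, we
obtain the claim with $c=2$.
\end{proof}

We now prove Theorem \ref{main}. In characteristic $p$, consider the Hilbert
polynomial $P_q(t)=\chi(\cZ_0\otimes\cU_q(t))$. By \eqref{Kid}, it satisfies
the hypothesis of Lemma \ref{lemdiff} with $\zeta=1$ and $v=w$. Hence
\begin{equation}
\lim_{q\to\infty}\frac{\chi(\cZ_0\otimes\cU_q)}{\nu_q}=\frac{w}{2^{n+1}} .
\label{limit}
\end{equation}
Lemma \ref{lemlower}, applied to $\cC'=\cC$, shows that $w\geq 2^{n+1}$. It
also shows that $w\geq 2^{n+2}$ if $n$ is critical and $\tau=0$.

It remains to pass from characteristic zero to characteristic $p$. Let $k$
have characteristic zero. Choose a finite affine cover of $Y$ with a solution
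$h$ of \eqref{contr} on each of its members. Multiplication by these $h$
splits the sequences \eqref{ses} locally. When $n$ is critical, the
splittings express $\tau$ as an explicit \v Cech cocycle, and by Lemma
\ref{lemtau} we may choose a cochain whose coboundary is that cocycle.

These data and the identities between them involve finitely many
coefficients. So they are defined on a closed subscheme $\mathcal Y$ of the
projective space of matrices over a finitely generated subring $\Lambda$ of
$k$, from which $Y$ arises by base change. After inverting an element of
$\Lambda$, we may suppose that $2$ is invertible, that the given open sets
cover $\mathcal Y$, and that all fibres of $\mathcal Y$ have dimension $n$.

Take a geometric fibre over a closed point of $\operatorname{Spec}\Lambda$,
and let $Y'$ be an $n$-dimensional component of it, with the reduced
structure. The ground field of $Y'$ has odd characteristic. The identities
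$D^2=0$ and \eqref{contr} show that $Y'$ is a complete family of acyclic
differentials, with the same $n$ and $R$. When $n$ is critical, its secondary
class is represented by the restriction of the chosen cocycle, and is
therefore zero. The inequalities already proved apply to $Y'$, and Theorem
\ref{main} follows. \qed

\section{Similitudes, longer Jordan blocks, and local rings}
\label{complements}

We first return to the situation of Hurwitz and Radon. Define the numbers
$a_r$ by
\[
(a_1,\dots,a_8)=(2,4,4,8,8,8,8,16),\qquad a_{r+8}=16\,a_r .
\]
By their theorem, $a_r$ is the least size of a matrix $A$ of linear forms
with $A^{\mathrm t}A=(x_0^2+\dots+x_r^2)\cdot 1$.

\medskip\noindent
{\bf Complement I to Theorem \ref{main}.} {\sl Let $k$ have characteristic
zero. Let $X\subseteq\PP(M_R)$ be a closed subvariety of dimension $r\geq 1$
such that, for every $[A]\in X$, the matrix $A^{\mathrm t}A=AA^{\mathrm t}$
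is scalar and $\rk A\geq R/2$. If $r\not\equiv 1,2 \pmod 8$, then
$R\geq a_r$. In the two remaining cases, $R\geq a_r/2$.}

\begin{proof}
For $r=1$ there is nothing to prove, so let $n=r-1\geq 1$. The scalar is a
section of $\cO(2)$, and its zero locus contains a closed subvariety $Y$ of
dimension $n$. The symmetric matrices
\[
D=\begin{pmatrix}0&A^{\mathrm t}\\ A&0\end{pmatrix},\qquad [A]\in Y,
\]
form a graded complete family of acyclic differentials. The reduction at the
end of Section \ref{proof} preserves the symmetry of $D$. So we may suppose
that the characteristic is odd, and that $\tau=0$ if $n$ is odd.

Transposition commutes with $\partial\colon\cC_j\to\cC_{j-1}$ for odd $j$ and
anticommutes with it for even $j$. Let $E'_j\subseteq E_j$ consist of the
symmetric matrices for $j\equiv 0,1\pmod 4$ and of the skew matrices for
$j\equiv 2,3\pmod 4$. These spaces define a direct summand $\cC'$ of $\cC$,
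the complementary summand being given by the spaces $E'_{j+2}$. In particular
\begin{equation}
\cZ_0\cong\cZ_0'\oplus\cZ_2'(2).
\label{split}
\end{equation}
For $j=0,1,2,3$, the dimensions $w_j$ of the spaces $E'_j$ are
$R^2+R$, $R^2$, $R^2-R$, $R^2$.

The polynomial $P_{j,q}(t)=\chi(\cZ_j'\otimes\cU_q(j+t))$ depends only on $j$
modulo $4$, and \eqref{ses} gives
\[
P_{j,q}(t)+P_{j-1,q}(t+1)=w_j\,\chi(\cU_q(t)).
\]
Let $\mathrm i=\sqrt{-1}\in\mathbb C$. Then
$\sum_{j=0}^3\mathrm i^jP_{j,q}$ satisfies the hypothesis of Lemma
\ref{lemdiff} with $\zeta=\mathrm i$ and $v=2R$. Put $x=2^{1-r/2}R$. Taking
real parts yields the first of the limits
\[
\frac{P_{0,q}(0)-P_{2,q}(0)}{\nu_q}\longrightarrow x\cos\frac{\pi r}{4},
\qquad
\frac{P_{0,q}(0)+P_{2,q}(0)}{\nu_q}\longrightarrow \frac{x^2}{2},
\]
and the second follows from \eqref{limit} and \eqref{split}. If $4$ divides
$r$, then $n$ is critical, and the supertrace is non-zero on $E'_{n+1}$.
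Hence Lemma \ref{lemlower} gives
\[
x^2+2x\cos\frac{\pi r}{4}\ \geq\
\begin{cases}8&\text{if } 4\mid r,\\ 4&\text{otherwise.}\end{cases}
\]
For $r\equiv 1,2,\dots,8\pmod 8$, the number $x$ is therefore at least
\[
\sqrt2,\quad 2,\quad 2\sqrt2,\quad 4,\quad 2\sqrt2,\quad 2,\quad\sqrt2,\quad 2.
\]
For $r=8s+1,\dots,8s+8$, this says that $R/16^s$ is at least
$1,2,4,8,8,8,8,16$.
\end{proof}

We do not know whether the factor $2$ in the two exceptional residue classes
is needed.

A square-zero matrix is acyclic precisely when all of its Jordan blocks have
size $2$. The logarithmic bound on the dimension persists for blocks of any
one size, although we no longer claim that it is sharp.

\medskip\noindent
{\bf Complement II to Theorem \ref{main}.} {\sl Let $m\geq 2$ and $s\geq 1$,
the characteristic of $k$ being arbitrary. Let $Y\subseteq\PP(M_R)$ be a
closed subvariety that consists of nilpotent matrices all of whose Jordan
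blocks have size $m$. If $\dim Y\geq 4s-1$, then $R\geq\binom{2s}{s}$.}

\begin{proof}
Cutting with hyperplanes, we may take $n=\dim Y=4s-1$. The hypothesis says
that $D^m=0$ and $\rk D^{m-1}\geq R/m$. The second condition is open, and $Y$
is projective, so we may reduce to positive characteristic as before.

Let $\lambda$ and $\mu$ denote left and right multiplication by $D$ on $M_R$.
At each point of $Y$, the space $M_R$ is a free module over
$k[\lambda,\mu]/(\lambda^m,\mu^m)$. In this ring, each of the two elements
$\lambda-\mu$ and $\sum_{i=0}^{m-1}\lambda^i\mu^{m-1-i}$ generates the
annihilator of the other. Hence the bundle of centralizers
$\cZ=\ker(\lambda-\mu)$ has a locally split resolution
\[
\cdots\longrightarrow M_R\otimes\cO(-d_2)\longrightarrow
M_R\otimes\cO(-d_1)\longrightarrow\cZ\longrightarrow 0,
\qquad d_{2i-1}=im-1,\quad d_{2i}=im.
\]
Apply Lemma \ref{lemtest} to the $n$ integers $d_j$ with $1\leq j\leq 4s$ and
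$j\neq 2s$. The section $1$ of $\cZ$ and the resolution give
\[
h^0(\cU_q)\leq h^0(\cZ\otimes\cU_q)\leq
R^2\sum_{j=1}^{n+1}h^{j-1}(\cU_q(-d_j)).
\]
Only the term $j=2s$ can contribute to the order $q^n$. Therefore
\[
R^2\geq\prod_{j\neq 2s}\frac{d_j}{|d_j-d_{2s}|}.
\]
The factors with $j$ even multiply to $\binom{2s}{s}$. Those with $j$ odd
multiply to
\[
m\,\frac{\prod_{i=s+1}^{2s}(i-1/m)}{\prod_{i=1}^{s-1}(i+1/m)}
\ \geq\ m\binom{2s-1}{s}\ \geq\ \binom{2s}{s}. \qedhere
\]
\end{proof}

Since the rank lemma allows arbitrary varieties, it applies to the special
fibre of a blow-up. This gives a statement about differential modules that
needs no grading, no flag and no regularity hypothesis. We use the notions of
reduction and analytic spread as in \cite{hs}.

\medskip\noindent
{\bf Complement III to Theorem \ref{main}.} {\sl Let $(S,\mathfrak m)$ be a
Noetherian local ring, and let $D$ be a matrix over $S$ of even size $R$ with
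$D^2=0$. Suppose that the entries of $D$ generate an ideal
$I\subseteq\mathfrak m$ of height $g\geq 1$, and that the minors of size
$R/2$ generate a reduction of $I^{R/2}$. Then $R\geq 2^{g/2}$. If
$S/\mathfrak m$ has characteristic zero, then
$R\geq 2^{\lceil g/2\rceil}$.}

\begin{proof}
The graded ring $\bigoplus_j I^j/\mathfrak mI^j$ is generated by the classes
of the entries of $D$. Thus it defines a closed subscheme of the projective
space of matrices over $S/\mathfrak m$, and the tautological matrix has
square zero on that subscheme. By the hypothesis on the minors, they have no
common zero there. The dimension of the graded ring is the analytic spread of
$I$, which is at least $g$. Over an algebraic closure of $S/\mathfrak m$, the
subscheme therefore contains an ungraded complete family of acyclic
differentials of dimension $g-1$. Now apply Theorem \ref{main}.
\end{proof}

\section{The proof of the theorem in the introduction}
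\label{final}

Let $k$ have characteristic zero. In case (ii), we identify the pair $(A,B)$
with the odd endomorphism
\[
D=\begin{pmatrix}0&B\\A&0\end{pmatrix}
\]
of $W=k^R\oplus k^R$. In both cases the hypotheses then say that $D^2$ is
scalar and that $\rk D\geq\frac12\dim W$.

For $N=1$ the bounds are trivial. For $N\geq 2$, the scalar $D^2$ is a
section of $\cO(2)$, and its zero locus in $Y$ contains a closed subvariety
of dimension $n=N-2$. By the rank condition, this subvariety is a complete
family of acyclic differentials. Theorem \ref{main} gives
$R\geq 2^{\lfloor n/2\rfloor+1}=2^{\lfloor N/2\rfloor}$ in case (i) and
$R\geq 2^{\lceil n/2\rceil}=2^{\lfloor (N-1)/2\rfloor}$ in case (ii).

To see that the bounds are attained, let $R=2^m$. The spin representation
provides $2m+1$ pairwise anticommuting matrices $\gamma_i\in M_R$ with
$\gamma_i^2=1$. The matrix $D(x)=\sum x_i\gamma_i$ has square $\sum x_i^2$,
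and
\[
D(x)\gamma_i+\gamma_iD(x)=2x_i .
\]
Hence $\rk D(x)\geq R/2$ for $x\neq 0$. This is a linear family as in (i),
with $N=2m+1$. The pairs $(D(x)+y,\,D(x)-y)$ form a linear family as in (ii),
with $N=2m+2$: for $y\neq 0$ the difference of the two matrices is
invertible, and for $y=0$ each has rank at least $R/2$. Hyperplanes in these
families give the other parity of $N$. This proves the theorem. \qed

\medskip
Finally we spell out the consequence for matrix factorizations.

\begin{Corollary}
\label{cor}
Let $f$ be a non-zero form of degree $2d>0$ over a field of characteristic
zero, and let $c$ be the codimension in affine space of the common zero set
of its partial derivatives. If $A$ and $B$ are $R\times R$ matrices of forms
of degree $d$ such that $AB=BA=f\cdot 1$, then
$R\geq 2^{\lfloor (c-1)/2\rfloor}$.
\end{Corollary}

\begin{proof}
We may suppose the field to be algebraically closed. Choose a linear subspace
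$V$ of dimension $c$ that meets the common zero set only in the origin. With
$D$ as above, differentiation of $D^2=f\cdot 1$ gives
\[
D\,\frac{\partial D}{\partial x_i}+\frac{\partial D}{\partial x_i}\,D
=\frac{\partial f}{\partial x_i}\cdot 1 .
\]
Thus $\rk A+\rk B\geq R$ at every non-zero point of $V$. In particular,
$(A,B)$ defines a morphism $\PP(V)\to\PP(M_R\oplus M_R)$. It pulls $\cO(1)$
back to the ample bundle $\cO(d)$ and is therefore finite. Its image has
dimension $c-1$, and part (ii) of the theorem applies.
\end{proof}

\end{document}
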